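\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Gtwo}{\mathsf G_2}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
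\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PGSO}{PGSO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Trans}
\DeclareMathOperator{\simil}{sim}
\DeclareMathOperator{\disc}{disc}

\title[Long root $A$-packets for all forms of $\mathsf G_2$]{Global long root $A$-packets for all forms of $\mathsf G_2$, and Arthur's conjecture in the anisotropic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any group of type $\Gtwo$ over a number field. We prove Arthur's multiplicity formula for the long root $A$-packet of $G$ attached to an arbitrary cuspidal representation of $\PGL_2$, and we show that the packet fills out its near equivalence class. Baki\'c, Horawa, Li-Huerta and Sweeting treated split $G$ and dihedral representations, under hypotheses that include the non-vanishing of a central $L$-value. When $G$ is not split, we go on to prove Arthur's conjecture for the entire automorphic spectrum. The proofs use the trace formula twisted by triality and a non-unitary representation of split real $\mathsf E_8$.
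\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field. For a reductive group $G$ over $F$, Arthur's conjecture \cite{Art89} breaks the discrete automorphic spectrum $\cA_{\disc}(G)$ into global $A$-packets and predicts the multiplicity of each member. In this paper $G$ is any group of type $\Gtwo$, that is, the automorphism group of an octonion algebra over $F$. Such a group is determined by the set $\Sigma$ of real places at which it is compact. It is split when $\Sigma$ is empty and anisotropic otherwise.

We record an $A$-parameter $\psi$ by its image under the $7$-dimensional representation $\Std$ of $\widehat G=\Gtwo(\C)$, using Arthur's formal sums (\S\ref{ss:parameters}). Let $\cA_\psi(G)\subseteq\cA_{\disc}(G)$ be the sum of the irreducible subrepresentations that have the Satake parameters of $\psi$ at almost all places. The non-generic parameters fall into four families, where $\tau$ denotes a cuspidal automorphic representation of $\PGL_2$:
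\begin{itemize}
\item the \emph{principal} parameter $[7]$, which accounts for the constant functions;
\item the \emph{subregular} parameters, which concern only split $G$ and are treated in \cite{GGJ,Gan05};
\item the \emph{short root} parameters $[3]\boxplus\tau[2]$, treated for split $G$ by Gan--Gurevich \cite{GG06};
\item the \emph{long root} parameters $\Ad\tau\boxplus\tau[2]$. For these we write $\cA_\tau(G)$ in place of $\cA_\psi(G)$.
\end{itemize}

Gan--Gurevich \cite{GG09} constructed some cuspidal members of long root packets. Baki\'c--Horawa--Li-Huerta--Sweeting \cite[Theorem A]{BHLS}, using the local results of \cite{AHRR}, determined $\cA_\tau(G)$ when $G$ is split and $\tau$ is induced from a character $\chi$ of a quadratic extension $K/F$. They assume that $L(\frac12,\chi)\neq0$, that $K/F$ is unramified above $2$, and that $F$ is totally real with $\chi_v(-1)=1$ at the real places that split in $K$. Their method, a theta lift from $\PU_3$, depends on the first assumption in an essential way.

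We remove all of these restrictions, including those on $G$ and on $\tau$. In \S\ref{ss:longlocal} we attach to $\tau_v$ two representations $\pi_v^\pm$ of $G(F_v)$.
\begin{itemize}
\item For $v\notin\Sigma$, the representation $\pi_v^+$ is the Langlands quotient of $i_Q^G(\tau_v\lvert\det\rvert^{1/2})$, where $Q$ is the three-step parabolic subgroup. The representation $\pi_v^-$ is nonzero exactly when $\tau_v$ is a discrete series. It is then tempered, and it is irreducible unless $v$ is finite and $\tau_v$ is the Steinberg representation, when it has length two.
\item For $v\in\Sigma$, we have $\pi_v^+=0$. If $\tau_v$ is the discrete series of weight $2k\geq4$, then $\pi_v^-$ is irreducible and its highest weight is $k-2$ times the highest root. Otherwise $\pi_v^-=0$.
\end{itemize}

\begin{thmx}\label{thmA}
For every number field $F$, every form $G$ of $\Gtwo$ over $F$, and every cuspidal automorphic representation $\tau$ of $\PGL_2(\A)$,
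\[
\cA_\tau(G)\cong\bigoplus_{(\epsilon_v)_v}\ \bigotimes_v\!{}'\,\pi_v^{\epsilon_v},
\]
where the sum is over families of signs, almost all $+1$, with $\prod_v\epsilon_v=\epsilon(\frac12,\tau,\Sym^3)$. A summand fails to be cuspidal exactly when $G$ is split, all $\epsilon_v$ are $+1$, and $L(\frac12,\tau,\Sym^3)\neq0$.
\end{thmx}

\begin{remark}
For split $G$ this is \cite[Conjecture 4.1]{BHLS}, except that $\pi_v^-$ must be allowed to be reducible at Steinberg places. For dihedral $\tau$ there are no such places, and the sign is $\epsilon(\frac12,\chi)\epsilon(\frac12,\chi^3)$. The packet at a compact place is the one anticipated in \cite[\S4.4]{BHLS}.
\end{remark}

\begin{example}
Let $F=\Q$ and let $G(\RR)$ be compact. If $\tau$ comes from an eigenform of level one and weight $2k$, then $\epsilon(\frac12,\tau,\Sym^3)=-1$. So $\cA_\tau(G)$ is irreducible and unramified at every prime. This includes all odd $k$, for which $L(\frac12,\tau)=0$.
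\end{example}

For anisotropic $G$ we can determine the rest of the spectrum as well. Let $\Psi(G)$ be the set of discrete parameters of degree $7$ whose Langlands parameter factors through $\widehat G$ at every place, and which have the infinitesimal character of a finite-dimensional representation of $G(F_v)$ at every $v\in\Sigma$. Each $\psi\in\Psi(G)$ has a group $\cS_\psi$ of order $1$, $2$ or $4$ and a sign character $\epsilon_\psi$ (\S\ref{ss:component}). It also has local packets with pairings $\langle s,\pi_v\rangle$ (\S\ref{ss:end}).

\begin{thmx}\label{thmB}
Let $G$ be a non-split form of $\Gtwo$ over a number field. Then
\[
\cA_{\disc}(G)\cong\bigoplus_{\psi\in\Psi(G)}\ \bigoplus_{\pi}\pi^{\oplus m_\psi(\pi)},
\qquad
m_\psi(\pi)=\frac1{|\cS_\psi|}\sum_{s\in\cS_\psi}\epsilon_\psi(s)\prod_v\langle s,\pi_v\rangle,
\]
where $\pi$ runs over the global packet of $\psi$. Every $\psi\in\Psi(G)$ is generic, principal, short root or long root.
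\end{thmx}

\begin{remark}
Over $\Q$ and in level one, this is the formula predicted by Chenevier--Renard \cite[\S8]{CR}. For the split group, Takanashi \cite{Tak1} proved the multiplicity formula for generic parameters that come from $\PGL_3$ or $\SO_4$. Our formula for generic parameters also holds for the split group when the parameter is regular at one real place (Proposition \ref{prop:generic}). We do not decompose the whole discrete spectrum of the split group.
\end{remark}

We now describe the proof of Theorem \ref{thmA}. Following the program of Gan--Shin--Takanashi \cite{GST}, we view split $\Gtwo$ as an endoscopic group of $H=\PGSO_8$ twisted by triality. The stable trace formula of $\Gtwo$ then occurs both in the trace formula of $G$ and in the twisted trace formula of $H$. A local argument shows that its $\psi$-part is a multiple of one explicit stable character. The multiple is determined by the multiplicity of a single representation of $H(\A)$, which we compute from Arthur's theorem for $\SO_8$. The trivial summand of $\one\boxplus\Ad\tau\boxplus\tau[2]$ is what makes the passage from $\SO_8$ to $H$ possible. Central $L$-values play no part in this argument. In exchange, it gives no explicit construction of the automorphic forms.

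The same argument handles generic parameters, and short root parameters are transported from the split group. For Theorem \ref{thmB} it remains to show that every automorphic representation has a parameter. Triality gives a transfer to $\GL_8$. As explained in the introduction of \cite{GST}, one expects this transfer to contain the trivial character, and the difficulty is to prove it. We do so by using a real place. The terms in the next statement are defined in \S\ref{ss:parameters}.

\begin{thmx}\label{thmC}
Let $\Psi$ be a parameter for $\SO_8$ that is of type $\Gtwo$ and is regular at one real place. Then $\one$ is a summand of $\Psi$.
\end{thmx}

In the main case, a counterexample would give a pole of the exterior cube $L$-function, and hence a residual representation of $\mathsf E_8$. We show that its real component cannot be unitary. The idea of excluding a pole by local non-unitarity is due to H.~Kim \cite{Kim99}.

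We rely on Arthur's classification \cite{Art13}, the stable twisted trace formula \cite{MW16}, and the tempered $p$-adic character identities of \cite{Tak1}. The hypotheses under which these were first stated are supplied by \cite{AGIKMS} and \cite{HD}; see the introduction of \cite{GST}.

\subsection*{Outline}
Section \ref{s:parameters} classifies the parameters that we need. Section \ref{s:local} constructs the local packets and proves the local uniqueness statement. Section \ref{s:H} computes a multiplicity on $H$. Section \ref{s:mult} compares trace formulas and proves Theorem \ref{thmA}. Section \ref{s:exhaust} proves Theorems \ref{thmC} and \ref{thmB}.

\subsection*{Notation}
The adele ring of $F$ is $\A$, and $G^*$ is the split form of $G$. All classical groups are split, and parabolic induction is normalized. The Satake parameter at $v$ is denoted $c_v(-)$. The \emph{exponent} of an eigenvalue $z$ is $\log|z|/\log q_v$. For positive $m\in\frac12\Z$, we let $D_m$ be the irreducible representation of $W_\RR$ with infinitesimal character $\{\pm m\}$, so that $\det D_m=\sgn^{2m+1}$. We do not distinguish between a representation of $\GL_n$ over a local field and its Langlands parameter.

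\section{Global $A$-parameters}\label{s:parameters}
This section fixes the endoscopic groups and works out the possible shapes of a parameter that is regular at a real place.

\subsection{Endoscopic groups}
The elliptic endoscopic groups of $G$ are $G^*$, $G'=\SO_4$ and $\PGL_3$. The subgroup
\[
\widehat G'=(\SL_{2,\mathrm{short}}\times\SL_{2,\mathrm{long}})/\mu_2\subset\widehat G
\]
is the centralizer of an involution $s$. The restriction of $\Std$ to it is the sum of the symmetric square of the first factor and the tensor product of the two factors.

The group $S_3$ acts on $H=\PGSO_8$ by pinned automorphisms. Let $\theta\in S_3$ have order three. The elliptic endoscopic groups of $H\rtimes\theta$ are $G^*$, $G'$ and $\SL_3$; this computation is due to Gan (see \cite{GST}). The first two correspond to $\widehat G'\subset\widehat G\subset\widehat H=\Spin_8(\C)$. Each of the three $8$-dimensional representations of $\widehat H$ restricts to $\one\oplus\Std$ on $\widehat G$, and to the adjoint representation on the dual group of $\SL_3$.

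\subsection{Parameters}\label{ss:parameters}
A \emph{parameter} is a formal sum $\psi=\boxplus_i\sigma_i[d_i]$, where $\sigma_i$ is a unitary cuspidal representation of $\GL_{n_i}(\A)$. Its \emph{degree} is $\sum n_id_i$. It has a Langlands parameter $\phi_{\psi,v}$ at each place, and it is determined by almost all $c_v(\psi)$ \cite{JS}. We call $\psi$ \emph{generic} if all $d_i=1$; its \emph{shape} is then the list of the $n_i$. We call $\psi$ \emph{discrete} if its summands are distinct and of orthogonal type, and $\det\psi=1$. A \emph{parameter for $\SO_8$} is one of degree $8$ of the form $\Psi_1\boxplus\Psi_1^\vee\boxplus\Psi_0$ with $\Psi_0$ discrete.

At every place, the exponents of a unitary cuspidal representation of $\GL_n$ have absolute value less than $\frac12$ \cite{JS}. For $n=2$ they have absolute value less than $\frac16$ \cite{BB}.

\begin{definition}
A parameter $\Psi$ for $\SO_8$ is \emph{of type $\Gtwo$} if, for almost all $v$, the eigenvalues of $c_v(\Psi)$ have the form
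\begin{equation}\label{eq:type}
1,\ 1,\ x^{\pm1},\ y^{\pm1},\ z^{\pm1}\qquad\text{with }xyz=1.
\end{equation}
It is \emph{regular} at a real place $v_0$ if its infinitesimal character there is $\{0,0,\pm a,\pm b,\pm(a+b)\}$ for integers $a>b>0$. We apply the same terms to a discrete parameter $\psi$ of degree $7$ if they hold for $\one\boxplus\psi$. We call $\psi$ \emph{regular generic} if it is generic, of type $\Gtwo$, and regular at some real place, always denoted $v_0$.
\end{definition}

Condition \eqref{eq:type} says that $c_v(\Psi)$ comes from $\widehat G$. Regularity says that the infinitesimal character comes from a finite-dimensional representation of $\Gtwo$.

\begin{lemma}\label{lem:discrete}
A parameter $\Psi$ for $\SO_8$ that is regular at $v_0$ is discrete. If it is generic, then
\begin{equation}\label{eq:real}
\phi_{\Psi,v_0}=D_{a+b}\oplus D_a\oplus D_b\oplus\one\oplus\sgn.
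\end{equation}
\end{lemma}
\begin{proof}
By integrality and the bound on exponents, each $\sigma_{i,v_0}$ is a sum of copies of $\one$, $\sgn$ and various $D_m$. So every summand of $\Psi$ has an infinitesimal character symmetric about $0$. If $\Psi_1\neq0$, then $\Psi_1$ must have degree one, and $\Psi_0$ has infinitesimal character $\{\pm a,\pm b,\pm(a+b)\}$. At $v_0$ it is then a sum of terms $D_m[d]$ with $2m+d$ odd. Such a term has determinant $\sgn^d$, so $\det\Psi_0$ is $\sgn^3$ at $v_0$, a contradiction. The last assertion follows from $\det\Psi=1$.
\end{proof}

\begin{lemma}\label{lem:nongeneric}
Let $\Psi$ be a non-generic parameter for $\SO_8$ that is of type $\Gtwo$ and regular at $v_0$. Then $\Psi=\one\boxplus\psi$, where $\psi$ is principal, short root or long root.
\end{lemma}
\begin{proof}
By \eqref{eq:type}, the exponents at almost every place are $\pm e_i$ with $e_1\geq e_2\geq e_3\geq e_4=0$ and $e_1=e_2+e_3$. Consider the partition of $8$ in which $d_i$ occurs $n_i$ times. The partitions $(4^2)$ and $(2^4)$ give $e_4\neq0$. The partitions $(5,1^3)$ and $(3,1^5)$ give $e_1>e_2+e_3$. The partition $(5,3)$ contradicts regularity.

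For $(3^2,1^2)$ we have $\Psi=A[3]\boxplus B$, with $A$ and $B$ orthogonal of degree $2$. By regularity, $A$ is induced from a Hecke character $\chi$ of infinite order of a quadratic extension. At a split place, let $u^{\pm1}$ be the eigenvalues of $A$. Two of the pairs in \eqref{eq:type} are $(q_vu)^{\pm1}$ and $(q_vu^{-1})^{\pm1}$, so the third is $u^{\pm2}$. Hence $u\in\{1,u^{\pm2}\}$, and $u^3=1$. This gives $\chi^3=1$, a contradiction.

For $(7,1)$ and $(3,2^2,1)$, the parameter is $\omega[7]\boxplus\omega'$ or $\omega[3]\boxplus\tau[2]\boxplus\omega'$. The only eigenvalues of absolute value one come from $\omega$ and $\omega'$, so both characters are trivial.

For $(2^2,1^4)$ we have $\Psi=\tau[2]\boxplus B$ with $B$ generic. If $c_v(\tau)$ has eigenvalues $t^{\pm1}$, then two pairs in \eqref{eq:type} are $(q_v^{1/2}t)^{\pm1}$ and $(q_v^{1/2}t^{-1})^{\pm1}$. The third belongs to $B$, so it is $t^{\pm2}$ and not $q_v^{\pm1}$. Thus $B=\one\boxplus\Ad\tau$.
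\end{proof}

\begin{lemma}\label{lem:twist}
If the list \eqref{eq:type} contains $-1$, then it is invariant under negation. Consequently, if $\Psi$ is discrete and of type $\Gtwo$, and $\omega$ is the determinant of one of its summands, then $\Psi\otimes\omega=\Psi$.
\end{lemma}
\begin{proof}
If $x=-1$, the list is $1,1,-1,-1,y^{\pm1},-y^{\pm1}$. At a place where $c_v(\omega)=-1$, the summand is self-dual with determinant $-1$, so it has the eigenvalue $-1$.
\end{proof}

\subsection{Component groups}\label{ss:component}
Let $\psi$ be principal, short root, long root or regular generic. Then $\one\boxplus\psi$ is discrete. Let $\cS_\psi$ be the set of subsums of $\psi$ with even degree and trivial determinant. It is a group under symmetric difference.

For a short or long root parameter, $\cS_\psi$ has one nontrivial element, namely $\tau[2]$. The value of Arthur's character $\epsilon_\psi$ on it is $\epsilon(\frac12,\tau)$ or $\epsilon(\frac12,\tau,\Sym^3)$, respectively. In the other cases $\epsilon_\psi$ is trivial.

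An \emph{endoscopic pair} for $\psi$ is a pair $(\sigma_1,\sigma_2)$ of discrete automorphic representations of $\GL_2(\A)$, with inverse central characters, such that $\psi=\Ad\sigma_1\boxplus(\sigma_1\boxtimes\sigma_2)$. We identify it with $(\sigma_1\chi,\sigma_2\chi^{-1})$ for every Hecke character $\chi$. Let $n(\sigma_1,\sigma_2)$ be the number of Hecke characters that fix both $\sigma_1$ and $\sigma_2$ under twisting. We use Ramakrishnan's theorems \cite{Ram} that $\sigma_1\boxtimes\sigma_2$ is automorphic and that $\Ad\sigma$ determines $\sigma$ up to twist.

\begin{lemma}\label{lem:pairs}\hfill
\begin{enumerate}
\item A regular generic $\psi$ has shape $(7)$, $(1,6)$, $(3,4)$, $(1,2,4)$ or $(1,2,2,2)$. The order of $\cS_\psi$ is then $1$, $1$, $2$, $2$ or $4$, respectively.
\item Let $\psi$ be short root, long root or regular generic. Then $(\sigma_1,\sigma_2)\mapsto\sigma_1\boxtimes\sigma_2$ is a bijection from endoscopic pairs to nontrivial elements of $\cS_\psi$, and $n(\sigma_1,\sigma_2)=|\cS_\psi|/2$.
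\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:real}, exactly one summand has odd degree. A summand of degree $1$ or $2$ has nontrivial determinant. So if all determinants are trivial, the shape is $(7)$ or $(3,4)$. Any nontrivial determinant $\omega$ is itself a summand, by Lemma \ref{lem:twist} applied to $\one\boxplus\psi$. In that case the odd summand is $\omega$ and all determinants lie in $\{1,\omega\}$. The list follows.

(2) For short and long root parameters, the only pairs are $(\one,\tau)$ and $(\tau,\one)$, respectively. Let $\psi$ be generic, and write $\psi=A\boxplus B$ with $B\in\cS_\psi$ nontrivial. Then $B$ has degree $4$. By \cite{Art13} for $\SO_4$, we have $B=\sigma_1\boxtimes\sigma_2$ with $\sigma_i$ cuspidal and of inverse central characters. Put $A_i=\Ad\sigma_i$.

Condition \eqref{eq:type} says that $c_v(A)$ equals $c_v(A_1)$ or $c_v(A_2)$. Let $\langle X,Y\rangle$ be the order of the pole of the partial $L$-function of $X\times Y$ at $1$. We get
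\[
\langle A,A\rangle+\langle A_1,A_2\rangle=\langle A,A_1\rangle+\langle A,A_2\rangle.
\]
Each of $A,A_1,A_2$ has the form $\sgn\oplus D_m$ at $v_0$. So each is either cuspidal, or the sum of a cuspidal representation of $\GL_2$ and its determinant. Suppose that $A\neq A_1,A_2$. Then $A$ can share only a character with $A_i$. The identity forces all three to contain the same character, and then its left side is at least $3$ and its right side is $2$. Hence $A=A_1$ after relabeling, and $(\sigma_1,\sigma_2)$ is an endoscopic pair.

Since $\wedge^2B=A_1\boxplus A_2$, any other pair with image $B$ is $(\sigma_1,\sigma_2\chi)$ with $B\otimes\chi=B$. Then $\one\boxplus A_1$ and $(\one\boxplus A_2)\otimes\chi$ have a common summand. It is a character, because $A_1$ and $A_2$ involve different $D_m$ at $v_0$. So $\chi=\chi_1\chi_2$ with $\sigma_i\chi_i\cong\sigma_i$, and the two pairs coincide. The same observation gives $n(\sigma_1,\sigma_2)=\langle B,B\rangle$, which is $|\cS_\psi|/2$ by (1).
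\end{proof}

\section{Local $A$-packets}\label{s:local}
Throughout this section $k$ is a completion of $F$. Thus $G$ is split over $k$, unless $k=\RR$ and $G(k)$ is compact. We construct the long root packets, and then characterize their stable characters by means of $H$. Over $p$-adic fields, $A$-packets and their character identities were obtained by Takanashi \cite{Tak2}. We derive what we need from the tempered case, in a way that also covers $\RR$ and $\C$.

\subsection{$L$-packets}\label{ss:Lpackets}
An $L$-parameter $\phi$ with values in $\widehat G$ is determined by $\Std\circ\phi$ \cite{Gri}. Let $\Pi_\phi(G)$ be its $L$-packet, constructed in \cite{GS2} when $k$ is $p$-adic. Each member $\pi$ has an irreducible character $\langle-,\pi\rangle$ of the component group of $\phi$. For $p$-adic $k$, every irreducible character occurs exactly once \cite{GS2,Tak1}. We regard $G$ as a pure inner form of $G^*$, and normalize all pairings and transfer factors by a Whittaker datum. The Kottwitz sign of $G$ is always $+1$.

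If $\phi$ is not tempered, then $\Pi_\phi(G^*)$ has one member. In the character formulas of this subsection, that member is replaced by its standard module. Put
\[
\Theta_\phi=\sum_{\pi\in\Pi_\phi(G^*)}\langle1,\pi\rangle\tr\pi.
\]
When $\phi$ takes values in $\widehat G'$, let $\Theta'_\phi$ be the corresponding stable standard character of $G'(k)$.

\begin{theorem}[{\cite{She08}, \cite[Theorem 0.1]{Tak1}}]\label{thm:ECI}
The distribution $\Theta_\phi$ is stable. If $f^*$ and $f'$ are transfers of a test function $f$ on $G(k)$, then
\[
\Theta_\phi(f^*)=\sum_{\pi\in\Pi_\phi(G)}\langle1,\pi\rangle\tr\pi(f),\qquad
\Theta'_\phi(f')=\sum_{\pi\in\Pi_\phi(G)}\langle s,\pi\rangle\tr\pi(f).
\]
\end{theorem}

The cited results treat tempered $\phi$, and the general case follows by parabolic induction.

When $k=\RR$, a discrete $\phi$ has three members on the split group and one on the compact group. They correspond to the four ways of declaring each simple root compact or noncompact. If a simple root $\gamma$ is viewed as a cocharacter of the dual torus, then
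\begin{equation}\label{eq:compactroot}
\langle\gamma(-1),\pi\rangle=-1\iff\gamma\text{ is compact for }\pi.
\end{equation}
Other parameters have empty packets on the compact group.

\begin{lemma}\label{lem:basis}
The $\Theta_\phi$ form a basis of the stable virtual characters of $G^*(k)$.
\end{lemma}
\begin{proof}
For archimedean $k$, see \cite[Chapter 18]{ABV}. Let $k$ be $p$-adic. The identities of \cite[Theorem 0.1]{Tak1} hold for all elliptic endoscopic groups. So any virtual character is a combination of the $\Theta_\phi$ plus a sum $Y$ of transfers from proper endoscopic groups. The average of $Y$ over a regular elliptic stable class is zero. If $Y$ is stable, it therefore vanishes on the elliptic set, and so it is a combination of properly induced characters \cite{Kaz}. These lie in the span of the $\Theta_\phi$, since every proper Levi subgroup is a torus or $\GL_2$. Linear independence is that of standard characters.
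\end{proof}

\subsection{Transfer to $\PGSO_8$}\label{ss:twisted}
An irreducible representation $\Pi$ of $H(k)$ restricts to $\SO_8(k)$ as a multiplicity-free sum of $H(k)$-conjugate representations \cite{AP}. Their common $8$-dimensional Langlands parameter is the \emph{standard parameter} of $\Pi$. Two representations whose restrictions meet differ by a character $\chi\circ\simil$, where $\chi^2=1$ and $\simil$ is the similitude factor.

Let $\Phi$ be an $L$-parameter of $\SO_8$ that contains $\one$. The members of its $L$-packet are stable under $\mathrm O_8(k)$ \cite[Theorem 2.2.4]{Art13}. Exactly one of them has a standard module that is generic for the chosen Whittaker datum, and its character is trivial \cite{Art13,Ato,She08}. By \cite[Theorem 3.3]{Kal},
\begin{equation}\label{eq:conj}
\langle x,\pi^g\rangle=\omega_x(\simil g)\langle x,\pi\rangle\qquad(g\in H(k)),
\end{equation}
where $\omega_x$ is the determinant of $\Phi$ on the $(-1)$-eigenspace of $x$.

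\begin{lemma}\label{lem:unique}
If $\Pi$ and $\Pi\otimes(\chi\circ\simil)$ are both $\theta$-stable, then they are isomorphic. Hence at most one $\theta$-stable generic standard module has standard parameter $\Phi$, and it is $S_3$-stable.
\end{lemma}
\begin{proof}
The character $\xi=\chi\circ\simil$ satisfies $\xi^2=\xi\xi^\theta\xi^{\theta^2}=1$. The group of self-twists of $\Pi$ is $\theta$-stable and contains $\xi\xi^\theta=\xi^{\theta^2}$, so it contains $\xi$. Uniqueness follows because $H(k)$ permutes the Whittaker data of $\SO_8$ transitively. The outer automorphism that comes from $\mathrm O_8$ preserves the standard parameter, genericity and $\theta$-stability, which gives the last claim.
\end{proof}

An $S_3$-stable irreducible or standard module extends to $H(k)\rtimes S_3$. The resulting action of $\theta$ is canonical, because both characters of $S_3$ are trivial on $\theta$. As in \cite{Tak1}, we use this action to define the twisted character $\widetilde\Pi$. It fixes Whittaker functionals and spherical vectors. For any other $\theta$-stable representation, fix an arbitrary extension. The twisted characters of $\theta$-stable standard modules form a basis of the twisted virtual characters.

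Let $\Tr$ denote spectral transfer from $G^*$ or $G'$ to $H\rtimes\theta$.

\begin{prop}\label{prop:transfer}
Let $\phi$ be an $L$-parameter of $G^*$, and put $\Phi=\one\oplus\Std\circ\phi$. There is a $\theta$-stable generic standard module $I_\phi$ with standard parameter $\Phi$. The difference $\Tr\Theta_\phi-\widetilde I_\phi$ is a combination of twisted characters of non-generic standard modules with standard parameter $\Phi$. The same holds for $\Tr\Theta'_\phi-\widetilde I_\phi$ when $\phi$ takes values in $\widehat G'$. In particular, $\Tr$ is injective on stable virtual characters of $G^*(k)$.
\end{prop}
\begin{proof}
For $p$-adic $k$ and tempered $\phi$, this is contained in \cite[Theorem 0.1(2)]{Tak1}.

Suppose next that $\phi$ comes from a proper Levi subgroup $M'$ of the endoscopic group. Up to central tori, the corresponding $\theta$-stable Levi subgroup $M$ of $H$ is $\GL_2^3$ with the cyclic action, $\GL_2$ with the trivial action, or a torus. The norm identifies regular twisted classes in $M(k)$ with regular classes in $M'(k)$, and the transfer factor is $1$. So a representation $\sigma$ of $M'(k)$ transfers to the twisted character of the corresponding representation of $M(k)$, which is $\sigma^{\otimes3}$ in the first case. The claim follows because transfer commutes with induction \cite[Lemma 1.8]{GST}.

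The remaining case is that $k=\RR$ and $\phi$ is discrete for the endoscopic group. Write $\Theta$ for its stable character and $\lambda$ for its infinitesimal character. By \cite[IV.3]{MW16}, $\Tr\Theta$ is a combination of tempered twisted characters with infinitesimal character $\lambda$. We observe:
\begin{equation}\label{eq:realunique}
\parbox{0.82\textwidth}{if $\lambda$ is a nonzero element of the root lattice of $H$, then all tempered representations of $H(\RR)$ with infinitesimal character $\lambda$ have the same standard parameter.}
\end{equation}
Indeed, the parameter sends $j\in W_\RR$ to an involution of $\Spin_8(\C)$ that negates $\lambda$. A noncentral involution has trace zero on $\C^8$, so $\one$ and $\sgn$ occur equally often.

It remains to show that the generic coefficient of $\Tr\Theta$ is $1$. Let $E$ be the algebraic representation of $H$ with extreme weight $\lambda$. Its twisted character is a function $e$ of the norm. As a Weyl-invariant function on the torus of $\Gtwo$, this $e$ contains each conjugate of $\lambda$ once, and its other weights are shorter. The definition of transfer gives $\Tr(e\Theta)=\widetilde E\cdot\Tr\Theta$.

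Project both sides to infinitesimal character $0$. The projection of $e\Theta$ is the sum of the limits of discrete series at $0$, which is a principal series character. So the left side has generic coefficient $1$, by the previous case. On the right we have applied the translation functor from $\lambda$ to $0$. This functor commutes with $S_3$, kills non-generic irreducible representations, and sends generic ones to generic irreducible ones \cite{Vog78}, \cite[Chapter 7]{Vog81}. So the generic coefficient of $\Tr\Theta$ is also $1$.

Injectivity follows from Lemma \ref{lem:basis}, since $\Phi$ determines $\phi$.
\end{proof}

\subsection{Long root packets}\label{ss:longlocal}
Let $\tau$ be a local component of a cuspidal representation of $\PGL_2$, and let $\psi$ be the local long root parameter. For any $k$, let $\St$ be the infinite-dimensional constituent of the principal series of $\PGL_2(k)$ that contains $\one$. Consider the two $\widehat G'$-valued parameters
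\[
\phi=(\tau,\ |\cdot|^{1/2}\oplus|\cdot|^{-1/2}),\qquad\phi^\flat=(\tau,\St),
\]
and put
\[
\Theta_\psi=\Theta_\phi-\Theta_{\phi^\flat},\qquad\Theta'_\psi=\Theta'_\phi-\Theta'_{\phi^\flat}.
\]
Thus $\Theta'_\psi$ is the character of the representation $\tau\otimes\one$ of $G'(k)$.

\begin{definition}
Let $\pi^+$ be the Langlands quotient with parameter $\phi$ if $G$ is split over $k$, and $0$ otherwise. Let $\pi^-$ be the sum of the members $\pi$ of $\Pi_{\phi^\flat}(G)$, each taken $\frac12(\langle1,\pi\rangle-\langle s,\pi\rangle)$ times.
\end{definition}

\begin{lemma}\label{lem:degenerate}
Suppose that $\tau$ is not a discrete series. Then $\Theta_\psi$ is the character of an irreducible representation of $G^*(k)$ that is induced from a character of a Levi subgroup of semisimple rank one. The corresponding induced representation of $H(k)$ is also irreducible, and its twisted character is $\Tr\Theta_\psi=\Tr\Theta'_\psi$.
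\end{lemma}
\begin{proof}
Both $\phi$ and $\phi^\flat$ factor through the Levi subgroup with derived group $\SL_{2,\mathrm{long}}$. So only irreducibility needs proof. The argument is the same for $G^*$ and for $H$.

Let $\pm x$ be the exponents of $\tau$, so that $|x|<\frac16$. The character of the split torus attached to $\phi$ has exponent $1$ on a single coroot $\gamma^\vee$. On the coroots other than $\pm\gamma^\vee$, its exponents are among $\pm2x$, $\pm\frac12\pm x$ and $\pm\frac12\pm3x$. These have absolute value less than $1$, so the corresponding rank-one principal series are irreducible; here we use that our groups are adjoint. Hence all Borel subgroups for which $\gamma$ is positive give isomorphic principal series.

One of these principal series is the standard module, and another has our induced representation $X$ as a quotient. So the Langlands quotient $J$ is the only irreducible quotient of $X$. The same applies to $X^\vee$, and $J^\vee\cong J$. Thus $J$ is also the only irreducible submodule of $X$. It occurs once in $X$, so $X=J$.
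\end{proof}

\begin{prop}\label{prop:packet}
The representations $\pi^\pm$ are as described in the introduction, and
\[
\Theta_\psi(f^*)=\tr\pi^+(f)-\tr\pi^-(f),\qquad\Theta'_\psi(f')=\tr\pi^+(f)+\tr\pi^-(f).
\]
\end{prop}
\begin{proof}
If $\tau$ is not a discrete series, then $s$ is trivial in the component groups of $\phi$ and $\phi^\flat$. So $\pi^-=0$, and we apply Lemma \ref{lem:degenerate} and Theorem \ref{thm:ECI}.

Let $\tau$ be a discrete series. By Theorem \ref{thm:ECI}, we must check that $\pi^+$ is obtained from $i_Q^G(\tau\lvert\det\rvert^{1/2})$ by removing each $\pi\in\Pi_{\phi^\flat}(G)$ exactly $\frac12(\langle1,\pi\rangle+\langle s,\pi\rangle)$ times. On the compact group the induced representation is understood to be zero.

For $p$-adic $k$ we use the composition series of Mui\'c \cite{Mui}, as recalled in \cite[\S3]{GS1}, and the labels of \cite{GS2}. If $\tau\neq\St$, the component group of $\phi^\flat$ is $\{1,s\}$. The induced representation consists of $\pi^+$ and the generic member of $\Pi_{\phi^\flat}(G)$, and $\pi^-$ is the other member.

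If $\tau=\St$, the component group is $S_3$ and $s$ is a transposition. The members $\pi_{\mathrm{gen}}[1]$, $\pi_{\deg}[1]$ and $\pi_{\mathrm{sc}}[1]$ correspond to its trivial, two-dimensional and sign representations. The induced representation consists of $\pi^+$, $\pi_{\mathrm{gen}}[1]$ and $\pi_{\deg}[1]$, as required. Here $\pi^-=\pi_{\deg}[1]\oplus\pi_{\mathrm{sc}}[1]$.

Let $k=\RR$, and let $\tau$ have weight $2n$. Then $\phi^\flat$ has infinitesimal character $(a,b)=(n,n-1)$. If $n\geq2$, it is discrete, and $s=\alpha(-1)$ for the short simple root $\alpha$. By the Hecht--Schmid identity \cite[Chapter 8]{Vog81}, the induced representation consists of $\pi^+$ and the two discrete series for which $\alpha$ is noncompact. This is the required statement, by \eqref{eq:compactroot}. So $\pi^-$ is the quaternionic discrete series on the split group, and the finite-dimensional member on the compact group. The case $n=1$ follows by translation to the wall of the long simple root. This kills exactly the members for which that root is compact.
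\end{proof}

\subsection{A uniqueness statement}\label{ss:uniqueness}
Now let $\psi$ be the local component of a long root or regular generic parameter, and let $\Phi$ be the Langlands parameter of $\one\boxplus\psi$. In the generic case we do not yet know that $\Phi=\one\oplus\Std\circ\phi$ for some $\phi$. If it is, put $\Theta_\psi=\Theta_\phi$, and put $\Theta'_\psi=\Theta'_\phi$ for each factorization through $\widehat G'$. If it is not, put $\Theta_\psi=0$.

In the generic case all standard modules of $\psi$, on $G^*$ and on $H$, are irreducible. Indeed, the non-tempered ones are induced from generic representations, with exponents of absolute value less than $1$ on all coroots, so \cite{CS,HM,Vog78} apply.

When $\phi$ exists, let $\Pi_\psi$ be the Langlands quotient of $I_\phi$. Let $\ell$ be the coefficient of $\widetilde I_\phi$ in the basis of twisted standard characters. Proposition \ref{prop:transfer} gives
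\begin{equation}\label{eq:ell}
\ell(\Tr\Theta_\psi)=\ell(\Tr\Theta'_\psi)=1.
\end{equation}
We say that an irreducible representation of $H(k)$ \emph{lies over} $\psi$ if its restriction to $\SO_8(k)$ meets Arthur's packet for $\one\boxplus\psi$.

\begin{prop}\label{prop:W}
Let $W$ be the span of the $\Tr\Theta'_\psi$ and of the twisted characters of the $\theta$-stable representations that lie over $\psi$.
\begin{enumerate}
\item A stable virtual character $X$ of $G^*(k)$ with $\Tr X\in W$ is a multiple of $\Theta_\psi$.
\end{enumerate}
If $\phi$ exists, then moreover:
\begin{enumerate}
\setcounter{enumi}{1}
\item For $\theta$-stable $\Pi$ lying over $\psi$, the value $\ell(\widetilde\Pi)$ is $1$ if $\Pi=\Pi_\psi$ and $0$ otherwise.
\item Each constituent of $\Pi_\psi|_{\SO_8(k)}$ occurs once in Arthur's packet. If a representation lying over $\psi$ has standard parameter $\Phi\otimes\chi$ with $\chi^2=1$, then $\Phi\otimes\chi\cong\Phi$.
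\end{enumerate}
\end{prop}
\begin{proof}
If $\psi$ is generic, the representations lying over $\psi$ are irreducible standard modules with standard parameter $\Phi$. Everything then follows from Lemma \ref{lem:basis} and Proposition \ref{prop:transfer}.

Suppose that $\psi$ is long root and $\tau$ is not a discrete series. Then Arthur's packet is the restriction of the irreducible representation $\Pi_\psi$ of Lemma \ref{lem:degenerate}. By Lemma \ref{lem:unique}, $W$ is the line through $\Tr\Theta_\psi$, and we conclude by injectivity.

Now let $\tau$ be a discrete series. We have $\one\boxplus\psi=(\tau\otimes\tau)\oplus\tau[2]$. Put $\Phi^\flat=(\tau\otimes\tau)\oplus(\tau\otimes\St)$. Let $x$ be the element that is $1$ on the first summand and $-1$ on the second. For $\one\boxplus\psi$ it is the image of $-1$ in Arthur's $\SL_2$, and its endoscopic group is $\SO_4\times\SO_4$. Apply \cite[Theorem 2.2.1]{Art13} to $x$, and expand the character of $\tau\otimes\one$ on the second factor as in \S\ref{ss:longlocal}. We find that the sum of the members of Arthur's packet, with their multiplicities, is
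\begin{equation}\label{eq:SO8}
\sum_{\pi\in\Pi_\Phi(\SO_8)}I(\pi)-\sum_{\pi\in\Pi_{\Phi^\flat}(\SO_8)}\langle x,\pi\rangle\,\pi.
\end{equation}
Here $I(\pi)$ is the standard module of $\pi$, and the first sum is the restriction of $I_\phi$.

Since $\omega_x=1$, each sum in \eqref{eq:SO8} contributes $1$ to the dimension of Whittaker functionals, for every Whittaker datum. So no representation lying over $\psi$ is generic.

Next, every constituent of $I_\phi$ other than $\Pi_\psi$ is tempered with standard parameter $\Phi^\flat$. To see this, note that it has the same infinitesimal character as $\Pi_\psi$ (for $p$-adic $k$, see \cite[Corollary 5.5]{Xu}). Its Langlands exponent is strictly shorter than $(\frac12,\frac12,0,0)$. If $\tau$ is supercuspidal, then $\Phi$ and $\Phi^\flat$ are the only parameters with this infinitesimal character. Otherwise the infinitesimal character is integral. Then a nonzero Langlands exponent has an entry of size at least $1$, or two entries of size at least $\frac12$, so the constituent is tempered. Its standard parameter is determined by the infinitesimal character: this is standard for $p$-adic $k$, and it is \eqref{eq:realunique} for $k=\RR$.

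By \eqref{eq:SO8}, a representation lying over $\psi$ is therefore either a twist of $\Pi_\psi$, or tempered with standard parameter $\Phi^\flat$. Together with Lemma \ref{lem:unique}, this proves (2) and (3). It also shows that the elements of $W$ involve only standard modules with parameter $\Phi$ or $\Phi^\flat$. So in (1) we have $X=u\Theta_\phi+u'\Theta_{\phi^\flat}$ for some $u$ and $u'$.

Finally, consider the trace of $\theta$ on Whittaker functionals, which is a linear form on twisted virtual characters. By Proposition \ref{prop:transfer} it equals $u+u'$ on $\Tr X$, and it vanishes on $\Tr\Theta'_\psi$. It also vanishes on the non-generic representations that span the rest of $W$. Hence $u'=-u$.
\end{proof}

\section{Automorphic representations of $\PGSO_8$}\label{s:H}
Let $\psi$ be a long root parameter, or a regular generic parameter that factors through $\widehat G$ at every place. Put $\Psi=\one\boxplus\psi$ and $\Pi_\psi=\bigotimes'_v\Pi_{\psi_v}$. This section studies the multiplicity $m(\Pi_\psi)$ of $\Pi_\psi$ in the discrete spectrum of $H$.

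\subsection{The relation with $\SO_8$}
Arthur's group for $\Psi$ consists of the subsums $x$ of even degree, and we write $\omega_x=\det x$. Since $\Psi$ has a summand of odd degree, \cite[Theorem 1.5.2]{Art13} says that a member $\pi$ of the global packet contributes once to the discrete spectrum if $\langle-,\pi\rangle=\epsilon_\Psi$, and does not contribute otherwise.

The character $\epsilon_\Psi$ is trivial when $\psi$ is generic. In the long root case, we may replace $x$ by its complement and assume that $x$ is a subsum of $\one\boxplus\Ad\tau$. Then $\epsilon_\Psi(x)=\epsilon(\frac12,x\times\tau)$. Each character in $\one\boxplus\Ad\tau$ fixes $\tau$, so it contributes $\epsilon(\frac12,\tau)$, and at most one summand is not a character. It follows that $\epsilon_\Psi$ takes only the values $1$ and
\[
\epsilon_\Psi(\tau[2])=\epsilon(\tfrac12,\tau\times\tau\times\tau)=\epsilon(\tfrac12,\tau,\Sym^3).
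\]
So $\epsilon_\Psi$ is trivial if and only if $\epsilon_\psi$ is.

Let $H^+\subset H(\A)$ be the normal subgroup generated by $H(F)$ and the image of $\SO_8(\A)$. The similitude factor identifies $H(\A)/H^+$ with the compact group $F^\times\A^{\times2}\backslash\A^\times$. The space $L^2(H(F)\backslash H(\A))$ is induced from $L^2(H(F)\backslash H^+)$, and the latter is the part of the spectrum of $\SO_8$ with trivial central character.

Let $\pi_0$ be the constituent of $\Pi_\psi|_{\SO_8(\A)}$ whose local characters are all trivial. The pairing on Arthur's packet extends the one on the $L$-packet \cite[Proposition 7.4.1]{Art13}. So by \eqref{eq:conj}, the constituent $\pi_0^g$ has character $x\mapsto\omega_x(\simil g)$.

\begin{prop}\label{prop:upper}
We have $m(\Pi_\psi)\leq1$. If $\epsilon_\psi$ is nontrivial, then $m(\Pi_\psi)=0$.
\end{prop}
\begin{proof}
The restriction of $\Pi_\psi$ is multiplicity-free. By Proposition \ref{prop:W}(3), each of its constituents has automorphic multiplicity at most one. By Frobenius reciprocity, $m(\Pi_\psi)$ is at most the number of $H(F)$-orbits of automorphic constituents.

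The $H(F)$-orbits of constituents form a torsor under the dual of the finite group $Y$ of quadratic Hecke characters $\omega$ with $\Pi_\psi\otimes(\omega\circ\simil)\cong\Pi_\psi$. Let $\omega\in Y$ be nontrivial. Comparing Satake parameters in a half-spin representation gives $\Psi\otimes\omega=\Psi$. So $\omega$ is a summand of $\Psi$, and $\omega=\omega_x$ for $x=\one\boxplus\omega$. Hence distinct orbits have distinct characters, and at most one orbit is automorphic.

In the long root case, $x=\tau[2]$ has $\omega_x=1$. So no constituent is automorphic if $\epsilon_\Psi(x)=-1$.
\end{proof}

\subsection{Existence}
An extension of $\pi_0$ to $H(\A)$ has the right Satake parameters only up to a sign at each place. We remove these signs by using triality to transfer the half-spin representation to $\GL_8$, as in Chenevier--Gan \cite{CG}.

\begin{prop}\label{prop:exist}
Suppose that $\psi$ is long root with $\epsilon_\psi$ trivial, or generic of shape $(1,6)$. Then $m(\Pi_\psi)=1$.
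\end{prop}
\begin{proof}
The representation $\pi_0$ is automorphic. So it occurs in the restriction of a discrete automorphic representation $\Pi$ of $H(\A)$, and $\Pi_v\cong\Pi_{\psi_v}\otimes(\chi_v\circ\simil)$ for quadratic characters $\chi_v$. Let $\Psi^+$ be Arthur's parameter for the restriction of $\Pi^\theta$ to $\SO_8$. For almost all $v$, we have $c_v(\Psi^+)=\eta_vc_v(\Psi)$ with $\eta_v=\pm1$. Twisting $\Pi$ lets us multiply $(\eta_v)_v$ by any quadratic Hecke character.

We claim that, after such a twist, $c_v(\Psi)$ has the eigenvalue $-1$ whenever $\eta_v=-1$.

Let $\psi$ be long root. The exponents of $\Psi^+$ are $\pm(\frac12+x),\pm(\frac12-x),\pm2x,0,0$ with $0\leq x<\frac16$. One is at least $\frac12$, all are less than $1$, and one is zero. Hence $\Psi^+=\tau'[2]\boxplus B$, with $\tau'$ cuspidal on $\PGL_2$ and $B$ generic. The eigenvalues of exponent greater than $\frac13$ show that $c_v(\tau')=\eta_vc_v(\tau)$. So $\Ad\tau'=\Ad\tau$, and after a twist we may assume that $\tau'=\tau$. If $\eta_v=-1$, then $c_v(\tau)$ has eigenvalues $\pm i$, which gives the claim.

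Let $\psi$ have shape $(1,6)$. Its summand $\omega$ of degree one defines a quadratic extension $K$, which is complex above $v_0$. We have $\Psi\otimes\omega=\Psi$, so the base change of $\Psi$ is $\Psi_K=\one\boxplus\one\boxplus\rho\boxplus\rho^c$, with $\rho$ cuspidal on $\GL_3$. The parameter $\Psi^+$ is generic by its exponents, is fixed by $\omega$, and satisfies \eqref{eq:real}. It has three summands, since $\Psi^+\times\Psi^+$ and $\Psi\times\Psi$ have the same partial $L$-function.

Suppose that $\omega$ fixes each summand. Then $\Psi^+$ has shape $(2,2,4)$. So $\Psi^+_K$ contains characters $\chi_1$ and $\chi_2$ of weights $m_1>m_2\geq0$, where weight $m$ means that the component above $v_0$ is $(z/\bar z)^m$. The partial $L$-function of $\Psi^+_K\times\Psi^+_K\times\mu^{-1}$ has a pole at $1$ for $\mu=\chi_1^2$ and for $\mu=\chi_1\chi_2$. These have distinct positive weights. But this is also the $L$-function of $\Psi_K\times\Psi_K\times\mu^{-1}$. There, taking determinants shows that a pole requires $\mu$ to have weight $0$ or $\pm\frac23$ times the weight of $\det\rho$. This is a contradiction.

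So $\omega$ interchanges two summands of $\Psi^+$. Neither can contain a $D_m$ at $v_0$, so they are quadratic characters. After a twist, $\Psi^+$ contains $\one$, which gives the claim.

By Lemma \ref{lem:twist}, the classes $c_v(\Pi)$ and $c_v(\Pi_\psi)$ now agree in all three $8$-dimensional representations, so they are equal. Thus $\Psi^+=\Psi$, and $\Pi_v^\theta$ lies over $\psi_v$ at every place. On $\SO_8$, the map $\simil\circ\,\theta$ is the spinor norm. So $\Pi_v^\theta$ has standard parameter $\Phi_v\otimes\chi_v$, and Proposition \ref{prop:W}(3) gives $\Phi_v\otimes\chi_v\cong\Phi_v$.

If $\chi_v\neq1$, it follows that $\Phi_v$ contains $\one\oplus\chi_v$. So $\chi_v=\omega_x$ for some $x$. By \eqref{eq:conj}, $\chi_v\circ\simil$ is trivial on the stabilizer of $\pi_{0,v}$, and hence it is a self-twist of $\Pi_{\psi_v}$. Therefore $\Pi\cong\Pi_\psi$.
\end{proof}

\section{From $\PGSO_8$ to $\Gtwo$: multiplicities}\label{s:mult}
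We first compute the $\psi$-part of the stable trace formula of $G^*$. The multiplicities on every form $G$ then follow.

\subsection{The trace formulas}
Fix a sufficiently large finite set $S$ of places, a family $c=(c_v)_{v\notin S}$ of semisimple classes in $\widehat G$, and an archimedean infinitesimal character $\nu$. The $(c,\nu)$-parts of the stabilized trace formulas of $G$ and of $H\rtimes\theta$ are
\begin{align}
I^G(f)&=S^*(f^*)+\tfrac12S'(f')+(\text{a term from }\PGL_3),\label{eq:TF}\\
I^\theta&=\Tr S^*+\tfrac12\Tr S'+(\text{a term from }\SL_3).\label{eq:TTF}
\end{align}
See \cite{Art03} and \cite[X.8]{MW16}. Here $I^G$ and $I^\theta$ are the discrete parts, and $S^*$ and $S'$ are the stable discrete parts for $G^*$ and $G'$. All are distributions at the places in $S$. In \eqref{eq:TTF} the center of $\widehat H$ cancels from the coefficients \cite[\S6.4]{KS}. Neither $G^*$ nor $G'$ has outer automorphisms as an endoscopic datum, so in both formulas the coefficients are the inverse Tamagawa numbers.

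Each of these distributions is a combination of irreducible characters, or twisted characters, of which only finitely many are nonzero on a given test function. Moreover, $S^*$ is such a combination of the products $\bigotimes_{v\in S}\Theta_{\phi_v}$. Indeed, at a finite place, the representations whose parameters have a given restriction to inertia form a union of $L$-packets and a finite union of Bernstein components. The corresponding projector preserves the functions with vanishing stable orbital integrals, since these are the functions killed by all stable tempered characters \cite{Art96}. These projectors cut $S^*$ into stable virtual characters, to which Lemma \ref{lem:basis} applies. In particular, $\Tr S^*$ determines $S^*$.

A nontrivial $s\in\cS_\psi$ gives an endoscopic pair, and hence a factorization of each $\psi_v$ through $\widehat G'$. Let $\Theta'_{\psi,s}$ be the character of the restriction of $\sigma_1\otimes\sigma_2$ to $G'(F_S)$. In local pairings, $s$ stands for the central involution of this $\widehat G'$.

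\begin{lemma}\label{lem:terms}
Let $\psi$ be short root, long root or regular generic, and let $c=c(\psi)$.
\begin{enumerate}
\item Only the discrete spectra of $G$ and $H$ contribute to $I^G$ and $I^\theta$.
\item The term from $\PGL_3$ vanishes. If $\psi$ is long root or generic, so does the term from $\SL_3$.
\item If $\nu$ is the infinitesimal character of $\psi$, then $\frac12S'=|\cS_\psi|^{-1}\sum_{s\neq1}\Theta'_{\psi,s}$. Otherwise $S'=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A contribution from a proper Levi subgroup, or from $\PGL_3$, would force $\one\boxplus\psi$ to contain a nonzero parameter of the form $\Psi_1\boxplus\Psi_1^\vee$. But $\one\boxplus\psi$ is discrete.

A contribution from $\SL_3$ would give a parameter $\sigma$ of degree $3$ with $\Ad c_v(\sigma)=c_v(\one\boxplus\psi)$ for $v\notin S$. The exponents of $\Ad\sigma$ have the form $(2e,e,e,0)$. In the long root case these differ from $(\frac12+x,\frac12-x,2x,0)$, because $x<\frac16$. In the generic case $\sigma$ must be cuspidal, since otherwise $\Ad\sigma$ is not discrete and generic. Then the partial $L$-function of $\sigma\times\sigma^\vee$ would have a double pole at $1$, which is impossible.

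By Labesse--Langlands \cite{LL} (compare \cite[Theorem 4.1.2]{Art13}), an endoscopic pair contributes its restriction to the stable trace formula of $G'$ with coefficient $n(\sigma_1,\sigma_2)^{-1}$. So (3) follows from Lemma \ref{lem:pairs}.
\end{proof}

\subsection{The stable multiplicity formula}
Put $\Theta_\psi=\bigotimes_{v\in S}\Theta_{\psi_v}$. Let $e_\psi$ be $\epsilon(\frac12,\tau,\Sym^3)$ for long root $\psi$, and $1$ for generic $\psi$.

\begin{theorem}\label{thm:stable}
Let $\psi$ be long root or regular generic, and let $c=c(\psi)$. If $\psi$ factors through $\widehat G$ at every place and has infinitesimal character $\nu$, then
\[
S^*=e_\psi|\cS_\psi|^{-1}\Theta_\psi.
\]
Otherwise $S^*=S'=0$.
\end{theorem}
\begin{proof}
By Arthur's theorem for $\SO_8$, every representation that contributes to $I^\theta$ lies over $\psi_v$ at each place. So \eqref{eq:TTF} and Lemma \ref{lem:terms} give $\Tr S^*\in\bigotimes_{v\in S}W_v$, with $W_v$ as in Proposition \ref{prop:W}. By Proposition \ref{prop:transfer}, $S^*$ is then a finite sum. By Proposition \ref{prop:W}(1) and injectivity, $S^*=\kappa\Theta_\psi$ for a constant $\kappa$. This proves the last assertion, since an endoscopic pair provides a factorization at every place.

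Now assume that $\psi$ factors everywhere and has infinitesimal character $\nu$. Apply $\bigotimes_v\ell_v$ to \eqref{eq:TTF}. By Proposition \ref{prop:W}(2), the left side becomes the trace of $\theta$ on the multiplicity space of $\Pi_\psi$. This space is a representation of $S_3$ of dimension at most one, so the trace is $m(\Pi_\psi)$. By \eqref{eq:ell}, we obtain
\[
\kappa=m(\Pi_\psi)-1+|\cS_\psi|^{-1}.
\]
For long root $\psi$, Propositions \ref{prop:upper} and \ref{prop:exist} give $m(\Pi_\psi)=\frac12(1+e_\psi)$, so $\kappa=\frac12e_\psi$.

For generic $\psi$ we must rule out $m(\Pi_\psi)=0$. For shape $(1,6)$ this is Proposition \ref{prop:exist}.

For shape $(7)$, the identity $\wedge^3\Std=\Sym^2\Std\oplus\Std$ shows that the partial exterior cube $L$-function of $\psi$ has a pole at $1$. Hundley--Liu \cite{HL} prove that a cuspidal representation of $\GL_7$ with this pole, and with almost all Satake parameters in $\widehat G$, is a weak lift of a cuspidal representation of $G^*$. Hence $I^{G^*}=S^*$ is nonzero for large $S$, and $\kappa\neq0$.

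In the remaining cases there is a nontrivial $s\in\cS_\psi$. Let $\pi$ be a member of the packet on $G^*$ that is generic away from $v_0$ and has $\langle s,\pi_{v_0}\rangle=-1$. It exists because the split real group carries three of the four characters of $(\Z/2)^2$. By \eqref{eq:TF}, its multiplicity is
\[
\kappa+|\cS_\psi|^{-1}\sum_{s'\neq1}\langle s',\pi_{v_0}\rangle<\kappa+1-|\cS_\psi|^{-1}=m(\Pi_\psi).
\]
A multiplicity is nonnegative, so $m(\Pi_\psi)=1$.
\end{proof}

\subsection{Long root and generic parameters}
\begin{proof}[Proof of Theorem \ref{thmA}]
Insert Theorem \ref{thm:stable} and Lemma \ref{lem:terms} into \eqref{eq:TF}, and use Proposition \ref{prop:packet}. For all large $S$, the character of $G(F_S)$ on the vectors of $\cA_\tau(G)$ that are unramified outside $S$ is
\[
\frac{e_\psi}2\bigotimes_{v\in S}(\tr\pi_v^+-\tr\pi_v^-)+\frac12\bigotimes_{v\in S}(\tr\pi_v^++\tr\pi_v^-)
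=\sum_{\prod\epsilon_v=e_\psi}\ \bigotimes_{v\in S}\tr\pi_v^{\epsilon_v}.
\]
Linear independence of characters gives the decomposition.

An anisotropic group has no residual spectrum. For split $G$, the results of \cite{Kim96,Zam} show that the residual part of $\cA_\tau(G)$ is $\bigotimes'_v\pi_v^+$ when $L(\frac12,\tau,\Sym^3)\neq0$, and is zero otherwise.
\end{proof}

The same substitution, with Theorem \ref{thm:ECI} in place of Proposition \ref{prop:packet}, gives the following.

\begin{prop}\label{prop:generic}
Let $G$ be any form of $\Gtwo$, and let $\psi$ be regular generic. Then $\cA_\psi(G)=0$ unless $\psi$ comes from a $\widehat G$-valued parameter $\phi_v$ at every place. In that case $\cA_\psi(G)$ is the sum of the $\pi=\bigotimes'_v\pi_v$ with $\pi_v\in\Pi_{\phi_v}(G)$, each with multiplicity $|\cS_\psi|^{-1}\sum_{s\in\cS_\psi}\prod_v\langle s,\pi_v\rangle$.\qed
\end{prop}

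\subsection{Short root parameters}
Let $\psi=[3]\boxplus\tau[2]$. Gan--Gurevich \cite{GG06} construct representations $\varrho_v^\pm$ of $G^*(F_v)$ and prove that
\begin{equation}\label{eq:GG}
\cA_\psi(G^*)\cong\bigoplus_{\prod\epsilon_v=\epsilon(\frac12,\tau)}\ \bigotimes_v\!{}'\,\varrho_v^{\epsilon_v}.
\end{equation}
The parameter $\psi$ is regular at a real place $v$ when $\tau_v$ is a discrete series of weight at least $6$. Then $\phi_v^\flat=(\St,\tau_v)$ is discrete, and $s=\beta(-1)$ for the long simple root $\beta$. In this case $\varrho_v^+$ is the Langlands quotient of $i_P^{G^*}(\tau_v\lvert\det\rvert^{1/2})$, where $P$ is the Heisenberg parabolic subgroup. The representation $\varrho_v^-$ is the discrete series in $\Pi_{\phi_v^\flat}(G^*)$ for which $\beta$ is compact; see \cite{LS} and \cite[\S\S10--11]{GG06}.

Assume that $\psi$ is regular at every $v\in\Sigma$. For $v\notin\Sigma$, put $\pi_v^\pm=\varrho_v^\pm$. For $v\in\Sigma$, put $\pi_v^+=0$ and let $\pi_v^-$ be the member of $\Pi_{\phi_v^\flat}(G)$.

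\begin{prop}\label{prop:short}
With these definitions, $\cA_\psi(G)$ is the direct sum of the $\bigotimes'_v\pi_v^{\epsilon_v}$ with $\prod_v\epsilon_v=\epsilon(\frac12,\tau)$.
\end{prop}
\begin{proof}
For each $v\in\Sigma$, let $V_v$ be an arbitrary irreducible representation of $G(F_v)$. Let $f_v$ have trace $1$ on $V_v$ and trace $0$ on the other irreducible representations. Let $h_v$ be a pseudo-coefficient of the discrete series of $G^*(F_v)$ that has the same parameter as $V_v$ and for which $\beta$ is compact. For $v\notin\Sigma$, let $f_v=h_v$ be arbitrary.

By Theorem \ref{thm:ECI}, every $\Theta_\phi$ takes the same value on $f_v^*$ and on $h_v$. So $S^*(f^*)=S^*(h)$. At $v\in\Sigma$, the local factor of $\Theta'_{\psi,s}$ is a properly induced character minus $\Theta'_{\phi_v^\flat}$. By \eqref{eq:compactroot}, its value on both $f'_v$ and $h'_v$ is $1$ if $V_v=\pi_v^-$ and $0$ otherwise. So \eqref{eq:TF} and Lemma \ref{lem:terms} give $I^G(f)=I^{G^*}(h)$.

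The character of $\varrho_v^+$ is that of its standard module minus the two discrete series for which $\beta$ is noncompact. Hence $\tr\varrho_v^\pm(h_v)=\tr\pi_v^\pm(f_v)$, and the result follows from \eqref{eq:GG}.
\end{proof}

\section{From $\Gtwo$ to $\GL_7$: exhaustion}\label{s:exhaust}
This section proves Theorem \ref{thmC}, starting with the local obstruction. We then show that every automorphic representation of a non-split $G$ has a parameter, which completes Theorem \ref{thmB}.

\subsection{A non-unitary representation of $\mathsf E_8(\RR)$}
We normalize invariant forms so that roots have square length $2$, and we identify roots with coroots. A maximal compact subalgebra of $\mathfrak{so}(4,4)$ is $\mathfrak k=\mathfrak{su}(2)^4$. We label its representations by their highest weights $(n_1,n_2,n_3,n_4)$, so that $\mathfrak p=(1,1,1,1)$.

\begin{lemma}\label{lem:D4}
Let $X$ be a Harish-Chandra module for $\mathfrak{so}(4,4)$ with infinitesimal character $(2,1,1,0)$. Suppose that an invariant Hermitian form on $X$ is positive definite on a $\mathfrak k$-submodule $V$ of type $(2,0,0,0)$. Then it is negative definite on some $\mathfrak k$-submodule of type $(1,1,1,1)$.
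\end{lemma}
\begin{proof}
We have $\mathfrak p\otimes V=W_+\oplus W_-$, where $W_+=(3,1,1,1)$ and $W_-=(1,1,1,1)$. Pull the form back along $\mathfrak p\otimes V\to X$, and let $3A_\pm$ be its trace on $W_\pm$ with respect to the tensor product inner product. Let $(Y_j)$ be an orthonormal basis of the real form of $\mathfrak p$. Let $(Z_i)$ and $(Z^i)$ be dual bases of $\mathfrak k$. Below, $v$ runs over an orthonormal basis of $V$.

The Casimir element acts on $X$ by $6-14=-8$, and that of $\mathfrak k$ acts on $V$ by $4$. So $\sum_jY_j^2$ acts on $V$ by $-12$, and
\[
A_++A_-=12.
\]
On $\mathfrak k$ the two Casimir elements act by $12$ and $4$. Since $\sum_jY_j^2$ commutes with $Z\in\mathfrak k$, we get
\[
\sum_jY_j[Z,Y_j]=-\tfrac12\sum_j[Y_j,[Y_j,Z]]=-4Z.
\]
The operator $\sum_iZ_i\otimes Z^i$ acts by $1$ on $W_+$ and by $-2$ on $W_-$. Therefore
\[
3(A_+-2A_-)=\sum_{i,j,v}\langle[Z_i,Y_j]Z^iv,Y_jv\rangle=4\sum_{i,v}\langle Z_iZ^iv,v\rangle=48.
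\]
The two equations give $A_-=-\frac43$.
\end{proof}

Let $\mathbf E$ be the split group of type $\mathsf E_8$, and let $\mathbf P$ be the maximal parabolic subgroup whose Levi subgroup $\mathbf M$ has type $\mathsf A_7$. The dual group of $\mathbf M$ is $\GL_8(\C)/\mu_3$, and it acts on the dual nilradical by
\begin{equation}\label{eq:nilradical}
\wedge^3\C^8\ \oplus\ \wedge^6\C^8\ \oplus\ (\C^8\otimes\det).
\end{equation}
We pull representations back along the dual isogeny $\mathbf M\to\GL_8$, which is bijective on real points. The character $\nu_0=\lvert\det\rvert^{1/3}$ takes the values $1$, $2$, $3$ on the roots in the three terms of \eqref{eq:nilradical}.

\begin{prop}\label{prop:E8}
Let $a>b>0$ be integers, and let $\sigma$ be the tempered representation \eqref{eq:real} of $\GL_8(\RR)$. Then the Langlands quotient $J$ of $X=i_{\mathbf P}^{\mathbf E}(\sigma\otimes\nu_0)$ is not unitary.
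\end{prop}
\begin{proof}
Write the weights of $\C^8$ as $x_1,x_1',\dots,x_4,x_4'$, in the order of \eqref{eq:real}. The module $X$ is induced from a cuspidal parabolic subgroup with imaginary roots $\pm\alpha_i$, where $\alpha_i=x_i-x_i'$ for $i\leq3$. Its Harish-Chandra parameter is $\lambda=(a+b)\alpha_1+a\alpha_2+b\alpha_3$. Let $\mathfrak k\oplus\mathfrak p$ now denote the Cartan decomposition of $\mathfrak e_8$. Let $\mathfrak q=\mathfrak l\oplus\mathfrak u$ be the parabolic subalgebra defined by $\lambda$, with Levi subgroup $L$.

By \cite[Theorem 6.6.15]{Vog81} (see also \cite[Chapter XI]{KV}), $X$ is cohomologically induced through $\mathfrak q$ from a principal series $Y$ of $L$ with dominant continuous parameter $\nu_0$. On the compact part of the Cartan subgroup, the inducing character of $Y$ is that of $X$ divided by $\det(\mathfrak u\cap\mathfrak p)$. Its differential is $\lambda-\rho(\mathfrak u)$.

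\emph{Step 1: the group $L$.} Choose coordinates on a compact Cartan subalgebra in which the compact roots are $\pm e_i\pm e_j$, and the noncompact roots are $\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs. Three orthogonal noncompact roots are unique up to the compact Weyl group. So we may take the $\alpha_i$ to have signs
\[
({+}{+}{+}{+}{+}{+}{+}{+}),\qquad({+}{+}{+}{+}{-}{-}{-}{-}),\qquad({+}{+}{-}{-}{+}{+}{-}{-}).
\]
Then $\lambda=(a+b,a+b,a,a,b,b,0,0)$.

Put $\beta_i=e_{2i-1}-e_{2i}$. The roots orthogonal to $\lambda$ form two irreducible systems. The first consists of the $\pm\beta_i$ and the $\frac12\sum\pm\beta_i$. The second consists of $\pm(e_7+e_8)$ and the four roots $\pm\frac12(1,1,-1,-1,-1,-1,\varepsilon,\varepsilon)$ with $\varepsilon=\pm1$. So the derived algebra of $L$ is $\mathfrak{so}(4,4)\oplus\mathfrak{su}(2,1)$. Adding up the roots that are positive on $\lambda$ gives
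\[
2\rho(\mathfrak u\cap\mathfrak p)=(15,15,9,9,5,5,0,0),\qquad2\rho(\mathfrak u\cap\mathfrak k)=(13,13,9,9,5,5,0,0).
\]

\emph{Step 2: an indefinite form on $Y$.} On the factor $\SU(2,1)$ the principal series is spherical. Indeed, the compact part of its Cartan subgroup is connected, and $\lambda-\rho(\mathfrak u)$ vanishes there.

The roots of $\mathfrak{so}(4,4)$ are real for the Cartan subgroup of $Y$. A simple system consists of the central node $\gamma_0=x_4-x_4'$ and the roots $\gamma_i=x_i+x_i'+x_4'$ for $1\leq i\leq3$. The values of $\nu_0$ on these are $0,1,1,1$, so this factor has infinitesimal character $(2,1,1,0)$.

The inducing character takes the value $-1$ at $\gamma_0^\vee(-1)$ and $+1$ at the other $\gamma_i^\vee(-1)$. Here we use that $\det D_m=\sgn$ for integral $m$, and that $\det(\mathfrak u\cap\mathfrak p)$ is trivial on $\SU(2)^4$. So on the finite group generated by these four elements, the inducing character agrees with the highest root. The characters of this finite group on $\mathfrak{su}(2)^4$ are the restrictions of the roots. The Weyl group permutes them transitively and preserves each $\mathfrak{su}(2)$, so each character occurs in each $\mathfrak{su}(2)$. By Frobenius reciprocity, $Y$ contains the type $(2,0,0,0)$.

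This type is fine, so it occurs in a Langlands quotient of $Y$ \cite[Chapter 4]{Vog81}. That quotient is Hermitian, because $\nu_0$ is real and the long Weyl element negates $\nu_0$ and fixes the rest of the inducing character. Pull its form back to $Y$. By Lemma \ref{lem:D4}, the form takes opposite signs on vectors of types $(2,0,0,0)$ and $(1,1,1,1)$ that are spherical for $\SU(2,1)$.

\emph{Step 3: the bottom layer.} After adding $2\rho(\mathfrak u\cap\mathfrak p)$, the highest weight of the type $(n_1,n_2,n_3,n_4)$ becomes $\lambda+e_1+e_2+\frac12\sum n_i\beta_i$. For our two types this is
\begin{gather*}
(a+b+2,\ a+b,\ a,\ a,\ b,\ b,\ 0,\ 0),\\
(a+b+\tfrac32,\ a+b+\tfrac12,\ a+\tfrac12,\ a-\tfrac12,\ b+\tfrac12,\ b-\tfrac12,\ \tfrac12,\ -\tfrac12).
\end{gather*}
Both are dominant for $\mathfrak k=\mathfrak{so}(16)$, because $a\geq b+1$ and $b\geq1$. So both types lie in the bottom layer, where cohomological induction preserves signatures \cite[Theorem 6.34]{KV}. Thus $X$ has an invariant Hermitian form that takes both signs.

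Now $J$ is the only irreducible quotient of $X$, and it occurs once in $X$. If $J$ were unitary, every invariant Hermitian form on $X$ would factor through $J$ and would be semidefinite.
\end{proof}

\subsection{The trivial summand}
\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemmas \ref{lem:discrete} and \ref{lem:nongeneric}, we may assume that $\Psi=\sigma_1\boxplus\dots\boxplus\sigma_r$ is discrete and generic. Suppose that no $\sigma_i$ is trivial. By Lemma \ref{lem:twist}, no $\sigma_i$ is then a character. So by \eqref{eq:real}, at most one summand contains no $D_m$ at $v_0$. It follows that a quadratic character that fixes $\Psi$ fixes every $\sigma_i$.

\emph{Case 1: $r\geq3$.} Some summand has degree $2$, and its determinant is nontrivial and fixes every summand. So all degrees are even, and the shape is $(2,2,4)$ or $(2,2,2,2)$. Choose a summand of degree $2$ that is some $D_m$ at $v_0$. Let $\omega$ be its determinant and $K$ the corresponding extension, which is complex above $v_0$. The only nontrivial self-twist of this summand is $\omega$, so every summand of degree $2$ has determinant $\omega$.

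Each $\sigma_i$ is induced from a cuspidal representation $\rho_i$ over $K$, and $\rho_i^c=\rho_i^\vee$. In degree $2$ this follows from the determinant. In degree $4$ it holds because $\rho_i$ is not self-dual above $v_0$. Thus $\Psi_K=R\boxplus R^\vee$ is multiplicity-free, where $R=\boxplus_i\rho_i$. In particular, $R$ does not contain $\one$.

Almost every $c_w(R)$ has the eigenvalue $1$. Hence
\[
\one\boxplus\wedge^2R\boxplus\det R=R\boxplus\wedge^3R,
\]
where all terms are automorphic because $R$ contains two characters. So $\wedge^3R=R^\vee\otimes\det R$ contains $\one$. That is, $R=\chi\boxplus\rho$ with $\chi\neq\one$ and $\det\rho=\one$.

Whenever $c_w(\chi)\neq1$, the class $c_w(\rho)$ has the eigenvalue $1$, and so it is self-dual. Therefore $\rho\boxplus\chi\rho^\vee=\rho^\vee\boxplus\chi\rho$. Since $\rho$ and $\rho^\vee$ are disjoint, we get $\rho=\chi\rho$, and so $\chi^3=\one$. The summands of $\rho$ have distinct infinitesimal characters above $v_0$, so $\chi$ fixes each of them. One of them is a character, so $\chi=\one$. This is a contradiction.

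\emph{Case 2: $r\leq2$.} The shape is $(8)$, $(2,6)$, $(3,5)$ or $(4,4)$. Let $\mathbf L\subseteq\mathbf M$ be the corresponding Levi subgroup of $\mathbf E$, which has corank $r$. Let $\sigma$ be a cuspidal constituent of the pullback of $\bigotimes\sigma_i$ to $\mathbf L$. We study the Eisenstein series $E(f,\nu)$ and the intertwining operators $M(w,\nu)$ for $\sigma$ near $\nu=\nu_0$.

The operator $M(w,\nu)$ is a product of rank-one operators, one for each reduced root of $\mathbf L$ that $w$ makes negative. A rank-one operator is holomorphic on the unitary axis. To the right of that axis its poles are simple, and they occur only if its cuspidal datum is self-associate \cite[IV.3.11--12]{MW95}.

When $r=2$, label the reduced roots in \eqref{eq:nilradical} by their degrees in the two blocks. The table lists all of them. In the last column we also give the type of the simple factor that the root generates together with $\mathbf L$.
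\[
\begin{array}{c|c|l}
\text{shape}&\mathcal R&\text{the other reduced roots}\\\hline
(2,6)&(1,2),(0,3)&\mathsf A_6:(2,1),(2,7);\quad\mathsf A_7:(1,5)\\
(3,5)&(1,2),(3,0)&\mathsf A_3:(1,5),(4,5);\quad\mathsf A_7:(2,1);\quad\mathsf D_5:(0,3),(3,3)\\
(4,4)&(1,2),(2,1)&\mathsf A_4:(3,0),(0,3),(5,4),(4,5);\quad\mathsf A_7:(3,3)
\end{array}
\]
No datum in the last column is self-associate. For $(3,3)$ in the last row, this is because $\sigma_1$ and $\sigma_2$ have different infinitesimal characters at $v_0$. In all other cases the parabolic subgroup itself is not self-associate. The root inside $\mathbf M$ vanishes on $\nu_0$. So only the roots in $\mathcal R$ can give a pole at $\nu_0$. When $r=1$, let $\mathcal R$ consist of the unique reduced root.

In every case $\mathcal R$ is a basis, and $\nu_0$ is a combination of its elements with positive coefficients. For $r=2$ this holds because $\nu_0$ is a positive multiple of the shape, which lies in the open cone spanned by $\mathcal R$.

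Put $p(\nu)=\prod_{\gamma\in\mathcal R}\langle\nu-\nu_0,\gamma\rangle$. Each $p(\nu)M(w,\nu)$ is holomorphic near $\nu_0$, and hence so is $p(\nu)E(f,\nu)$ \cite[IV.1.9]{MW95}. Let $E^*(f)$ be its value at $\nu_0$. An element $w$ contributes to the constant terms of $E^*(f)$ only if it makes all of $\mathcal R$ negative. For such $w$, the exponent $w\nu_0$ has a strictly negative coefficient on every simple root. By Langlands' criterion \cite[I.4.11]{MW95}, $E^*(f)$ is square-integrable.

We show that $E^*\neq0$. Let $w$ be the element that makes exactly the roots of \eqref{eq:nilradical} negative. The unramified part of $M(w,t\nu_0)$ is
\[
\frac{L^S(t,\Psi,\wedge^3)\,L^S(2t,\Psi,\wedge^2)\,L^S(3t,\Psi)}{L^S(1+t,\Psi,\wedge^3)\,L^S(1+2t,\Psi,\wedge^2)\,L^S(1+3t,\Psi)}.
\]
The tensor product of the two half-spin representations is $\C^8\oplus\wedge^3\C^8$. Since $\Psi$ is of type $\Gtwo$, this gives
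\[
L^S(t,\Psi,\wedge^3)=L^S(t,\Psi\times\Psi)/L^S(t,\Psi).
\]
The denominator is finite and nonzero at $t=1$, because $\Psi$ does not contain $\one$. So $L^S(t,\Psi,\wedge^3)$ has a pole of order $r$ at $t=1$, and it is finite and nonzero at $t=2$. The other four factors are absolutely convergent Euler products at $t=1$.

The local operators at $S$ do not vanish identically at any point. Thus $M(w,t\nu_0)$ has a pole of order at least $r$ at $t=1$, and $p(\nu)M(w,\nu)$ is nonzero at $\nu_0$. No other term can cancel it. Indeed, another term of the same constant term has the exponent $w\nu_0$ only in shape $(4,4)$. That term interchanges $\sigma_1$ and $\sigma_2$, so it lies in a different cuspidal representation.

Hence the representation induced from $\sigma\otimes\nu_0$ has an irreducible unitary quotient. Its component at $v_0$ is the representation $J$ of Proposition \ref{prop:E8}, a contradiction.
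\end{proof}

\subsection{Arthur's conjecture for non-split forms}\label{ss:end}
Let $\Sigma$ be nonempty, and let $\psi\in\Psi(G)$. By Lemma \ref{lem:nongeneric}, $\psi$ is of one of the four types in Theorem \ref{thmB}. Its local packets and pairings are as follows.
\begin{itemize}
\item For generic $\psi$ they are those of \S\ref{ss:Lpackets}.
\item For principal $\psi$ the packet consists of the trivial representation.
\item For short or long root $\psi$ the packet consists of the constituents of $\pi_v^\pm$. If $\pi_v$ occurs $n^\pm$ times in $\pi_v^\pm$, then $\langle1,\pi_v\rangle=n^++n^-$ and $\langle s,\pi_v\rangle=n^+-n^-$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorem \ref{thmA} and Propositions \ref{prop:generic} and \ref{prop:short} give the stated decomposition of $\cA_\psi(G)$ when $\psi\in\Psi(G)$ is not principal. For principal $\psi$, this space consists of the constants, by strong approximation. It remains to show that every irreducible automorphic representation $\pi$ of $G(\A)$ lies in some $\cA_\psi(G)$ with $\psi\in\Psi(G)$.

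Let $c$ and $\nu$ be the Satake parameters and the infinitesimal character of $\pi$. Since $G$ is anisotropic, $I^G\neq0$. At a place of $\Sigma$, the character $\nu$ is given by integers $a>b>0$. A real infinitesimal character of a unitary representation of $\PGL_3(\RR)$ or $\SL_3(\RR)$ has the form $(e,0,-e)$. This would give $b=0$ or $a=b$, respectively. So the last terms of \eqref{eq:TF} and \eqref{eq:TTF} vanish.

We claim that $(c,\nu)$ comes from a parameter $\Psi$ for $\SO_8$. If $S'\neq0$, then $(c,\nu)$ comes from a pair $(\sigma_1,\sigma_2)$ in the $L^2$-spectrum of $\GL_2$, and we take $\Psi=(\sigma_1\boxtimes\sigma_1^\vee)\boxplus(\sigma_1\boxtimes\sigma_2)$. If $S'=0$, then $S^*\neq0$ by \eqref{eq:TF}. So $I^\theta=\Tr S^*$ is nonzero, by Proposition \ref{prop:transfer}. Then $(c,\nu)$ comes from the discrete spectrum of a Levi subgroup of $H$, and we obtain $\Psi$ by restricting to $\SO_8$ and applying \cite{Art13}.

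The parameter $\Psi$ is of type $\Gtwo$, and it is regular at every place of $\Sigma$. By Lemma \ref{lem:discrete} and Theorem \ref{thmC}, we have $\Psi=\one\boxplus\psi$ with $\psi$ discrete, and $\pi\subseteq\cA_\psi(G)$. If $\psi$ is not generic, it factors through $\widehat G$ at every place by Lemma \ref{lem:nongeneric}. If $\psi$ is generic, it does so by Proposition \ref{prop:generic}. Hence $\psi\in\Psi(G)$.
\end{proof}

\end{document}
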